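\documentclass[10pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\N{{\mathcal N}}
\def\1{{\mathbf 1}}

\title{Weak $(1,1)$ Norms along Arbitrary Convex Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine, up to an absolute constant, the weak $(1,1)$ norm of the maximal function along any convex plane curve over any set of scales. No smoothness, curvature or doubling condition is assumed. It follows that, unless the curve begins with a line segment, there is no sequence of scales along which it differentiates $L^1$. We also show that once the curve has left its initial line, the weak $(1,1)$ norm of its truncated Hilbert transform is comparable to the total mass of the kernel.
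\end{abstract}

\section{Introduction}

Let $\gamma:[0,\infty)\to[0,\infty)$ be convex, with $\gamma(0)=0$. For $f\in L^1(\R^2)$, $r>0$ and a nonempty set of scales $R\subset(0,\infty)$, consider
$$A_rf(x,y):=\frac1r\int_0^r f(x-t,y-\gamma(t))\,dt,\qquad M_Rf:=\sup_{r\in R}A_r|f|.$$
After extending $\gamma$ to an odd or an even function on $\R$, we also have the truncated Hilbert transforms
$$H_{\varepsilon,T}f(x,y):=\int_{\varepsilon<|t|<T}f(x-t,y-\gamma(t))\,\frac{dt}t,\qquad 0<\varepsilon<T<\infty.$$
The \emph{weak $(1,1)$ norm} $\|U\|_w$ of an operator $U$ is the least $C\in[0,\infty]$ such that $\lambda|\{|Uf|>\lambda\}|\le C\|f\|_1$ for all $f\in L^1$ and $\lambda>0$. Given $r_k\to0$, we say that $\gamma$ \emph{differentiates $L^1$ along} $\{r_k\}$ if $A_{r_k}f\to f$ a.e.\ for every $f\in L^1(\R^2)$.

The theory of these operators in $L^p$, $1<p<\infty$, is classical. Curves of finite type are treated in the survey of Stein and Wainger \cite{SW}. For convex curves, which may be infinitely flat at the origin, Nagel, Vance, Wainger and Weinberg \cite{NVWW} characterized the $L^2$ boundedness of the Hilbert transform by doubling conditions. Bounds in $L^p$ for both operators were obtained under such conditions in \cite{Eight} and \cite{CCVWW}.

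The endpoint $p=1$ has been studied mainly for the parabola. There Christ and Stein \cite{CS} obtained an estimate on $L\log L$, Christ \cite{Christ} proved a bound from the parabolic Hardy space to weak $L^1$, and Seeger, Tao and Wright \cite{STW} reached $L\log\log L$. These papers leave the weak $(1,1)$ inequality open. For general convex curves there is a further question. The inequality holds for a line, so one may ask whether it survives when the curve is close enough to a line, or when the scales are sparse enough.

We answer these questions with a formula for the norm. Call a maximal open subinterval of $(0,\infty)$ on which $\gamma$ is affine an \emph{edge}. Let $S$ be the set of $t>0$ at which $\gamma$ is differentiable and which lie in the closure of no edge. Put
\begin{equation}\label{N}
\N(R):=\int_S\ \sup_{r\in R}\frac{\1_{(0,r)}(t)}r\,dt\ +\sum_{\text{edges }J}\ \sup_{r\in R}\frac{|J\cap(0,r)|}r .
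\end{equation}

\begin{theorem}\label{max}
For every convex $\gamma$ as above and every nonempty $R\subset(0,\infty)$,
$$\frac1{720}\,\N(R)\le\|M_R\|_w\le4\,\N(R).$$
\end{theorem}

For the Hilbert transform, let $t_0:=\sup\{t\ge0:\gamma\text{ is linear on }[-t,t]\}$.

\begin{theorem}\label{hilbert}
For the odd or the even extension of $\gamma$, and all $0<\varepsilon<T<\infty$ with $\varepsilon\ge t_0$,
$$\frac1{724}\log\frac T\varepsilon\le\|H_{\varepsilon,T}\|_w\le2\log\frac T\varepsilon.$$
\end{theorem}

These two theorems classify the convex curves that behave well on $L^1$.

\begin{corollary}\label{class}
\begin{enumerate}
\item[(a)] Let $r_k\to0$ be any sequence. Then $\gamma$ differentiates $L^1$ along $\{r_k\}$ if and only if $\gamma$ is linear on some interval $[0,c]$, $c>0$. Otherwise some $0\le f\in L^1(\R^2)$ has $\limsup_kA_{r_k}f=\infty$ a.e.
\item[(b)] The full maximal operator $M_{(0,\infty)}$ is of weak type $(1,1)$ if and only if $\gamma$ is affine on some interval $(0,c)$ and on some interval $(c',\infty)$.
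\item[(c)] The operators $H_{\varepsilon,T}$ are of weak type $(1,1)$ uniformly in $\varepsilon$ and $T$ if and only if the extended curve is a line.
\end{enumerate}
\end{corollary}

Our test functions come from the theory of Besicovitch sets. We use the binary digit construction of Sawyer \cite{Sawyer} and Keich \cite{Keich}, with unequally spaced slopes, together with an $L^2$ estimate of the kind used by C\'ordoba \cite{Cordoba}. Falconer \cite{Falconer} showed that the projections of a set can be prescribed in almost every direction. Here we need to prescribe the heights of the projections of a density, with a fixed share of the mass taking part in each direction.

Beyond standard real analysis, the proofs use only Stein's maximal principle \cite{Stein} and Calder\'on's transference argument \cite{Calderon}. Both are recalled where they are needed.

Section 2 describes the idea informally for a strictly convex curve. Section 3 states a lower bound for general graphs (Theorem \ref{main}) and derives the results above from it, along with a consequence for $C^1$ hypersurfaces. Section 4 reduces that bound to a statement about linear projections (Proposition \ref{key}), which is proved in Sections 5--7. Section 8 comments on the parameters and on the limits of the method.

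We write $|E|$ for the Lebesgue measure of $E$, and $\T=\R/\mathbb Z$. For a function $P$ on $\R^2$, the symbol $P_b$ will always denote its projection along the lines of slope $b$:
$$P_b(s):=\int_\R P(u,s+bu)\,du.$$
If $P$ is a probability density, then so is $P_b$. The superscript in $P^a$ is a parameter.

\section{Outline of the Argument for a Strictly Convex Curve}

This section is heuristic, and nothing later depends on it.

Take a probability density $P$ on the plane and shrink it to a density $f$ of diameter about $\delta$. At that size the curve looks like its tangent line. So at the point $(t,\gamma(t)+\delta s)$, both the maximal function and the Hilbert transform of $f$ have size about
$$\frac1{\delta t}\,P_{\gamma'(t)}(s).$$
Each dyadic range of $t$ contributes about $1$ to the $L^1$ norm of this function. If $P$ is an ordinary bump, different ranges contribute at different heights because of the factor $1/t$, and the weak $L^1$ norm stays bounded.

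On a strictly convex curve, however, the slope $\gamma'(t)$ determines $t$. Suppose that we can choose $P$ so that its projection at slope $\gamma'(t)$ has height about $\lambda t$ on a set of length about $1/(\lambda t)$. Then every dyadic range contributes at the single height $\lambda/\delta$, and the contributions add.

To find such a $P$, place equal masses at the $2^n$ points
$$\sum_{i=1}^n\epsilon_i2^{-i}(1,b_i),\qquad\epsilon_i\in\{0,1\},$$
where $b_1<\dots<b_n$ increase slowly. Project along the slope $b_i$. Once the first $i$ digits are fixed, the others move the projection by only about $2^{-i}(b_{i+1}-b_i)$. The whole projection therefore lies in a set of length about $b_{i+1}-b_i$. Thus its height at slope $b$ is governed by the spacing of the $b_i$ near $b$, and that spacing is ours to choose. An $L^2$ estimate will show that the projection is not concentrated on a much smaller set.

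\section{Main Theorem}

Convexity plays no part in the following lower bound, and the dimension is arbitrary.

\begin{theorem}\label{main}
Let $\gamma:\R^m\to\R$ be continuous and differentiable a.e. Let $k_1,\dots,k_N$ be bounded, compactly supported functions on $\R^m$ that are continuous a.e., and set
$$U_jf(x,y):=\int_{\R^m}f(x-t,y-\gamma(t))\,k_j(t)\,dt,\qquad Uf:=\max_j|U_jf|.$$
Suppose that a Borel set $E\subset\R^m$ and a Borel function $D:\R\to(0,\infty)$ satisfy
\begin{equation}\label{hyp}
\max_j|k_j(t)|\ge\frac1{D(\partial_1\gamma(t))}\qquad\text{for a.e.\ }t\in E.
\end{equation}
Then
$$\|U\|_w\ge\frac1{720}\int_E\frac{dt}{D(\partial_1\gamma(t))}.$$
\end{theorem}

\begin{remark}
The triangle inequality gives $\|U\|_w\le\int\max_j|k_j|$. The theorem says that this trivial bound is attained, up to a constant, on any part of the graph where the size of the kernels is a function of the slope.
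\end{remark}

For the next three claims, $\gamma$ is again a convex function as in the introduction. We will use the following consequences of convexity. The set $S$ and the edges cover all but countably many points of $(0,\infty)$. The derivative $\gamma'$ is strictly increasing on $S$, so it maps Borel subsets of $S$ to Borel sets. Different edges have different slopes, and none of these slopes belongs to $\gamma'(S)$.

\begin{claim}
Theorem \ref{main} implies Theorem \ref{max}.
\end{claim}

\begin{proof}
Replacing $R$ by a countable dense subset of itself does not change $\N(R)$, and changes $M_Rf$ only on a null set. By monotone convergence we may therefore assume that $R$ is finite. Write
$$k_r:=\frac1r\1_{(0,r)},\qquad w:=\max_{r\in R}k_r,\qquad\alpha_J:=\max_{r\in R}\frac{|J\cap(0,r)|}r,$$
and let $r_J\in R$ attain the last maximum.

For the lower bound, extend $\gamma$ by zero to the negative axis and take
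$$E:=\{t\in S:w(t)>0\}\ \cup\ \bigcup_J\big(J\cap(0,r_J)\big).$$
Define $D(\gamma'(t)):=1/w(t)$ for $t\in S\cap E$, let $D$ equal $r_J$ at the slope of the edge $J$, and let $D=1$ elsewhere. By the facts just listed, this is a well-defined Borel function. It satisfies (\ref{hyp}) for the kernels $k_r$, $r\in R$, and $\int_Edt/D(\gamma'(t))=\N(R)$. Hence $\|M_R\|_w\ge\N(R)/720$.

For the upper bound, let $f\ge0$ and $r\in R$. Up to a null set, $(0,r)$ consists of $S\cap(0,r)$, the edges contained in $(0,r)$, and an initial piece of at most one further edge. If $J\subset(0,r)$, then $1/r\le\alpha_J/|J|$. Therefore
\begin{equation}\label{upper}
A_rf(x,y)\le\int_0^\infty f(x-t,y-\gamma(t))\,K(t)\,dt+\sup_J\alpha_JM^Jf(x,y),
\end{equation}
where
$$K:=w\1_S+\sum_{J\text{ bounded}}\frac{\alpha_J}{|J|}\1_J,$$
and $M^Jf(x,y)$ is the supremum of the averages of $t\mapsto f(x-t,y-\gamma(t))$ over the bounded initial subintervals of $J$.

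Since $\int K\le\N(R)$, the first term in (\ref{upper}) has $L^1$ norm at most $\N(R)\|f\|_1$. Each $M^J$ is a translate of the one-sided Hardy--Littlewood maximal operator in a fixed direction, so $\|M^J\|_w\le1$. By a union bound, the second term has weak $(1,1)$ norm at most $\sum_J\alpha_J\le\N(R)$. Applying these two estimates at height $\lambda/2$ gives $\|M_R\|_w\le4\N(R)$.
\end{proof}

In the Hilbert transform, an edge contributes its whole logarithmic length. This needs a separate argument.

\begin{lemma}\label{edges}
Under the hypotheses of Theorem \ref{hilbert},
$$\|H_{\varepsilon,T}\|_w\ge\frac14\sum_{\text{\rm edges }J}\ \int_{J\cap(\varepsilon,T)}\frac{dt}t.$$
\end{lemma}

\begin{proof}
Put $W:=\|H_{\varepsilon,T}\|_w$ and $\Omega:=\{t:\varepsilon<|t|<T\}$. Take finitely many edges that meet $(\varepsilon,T)$, and let $J_1,\dots,J_N$ be their intersections with that interval. Write $\gamma(t)=p_jt+c_j$ on $J_j$, and set
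$$\ell_j(t):=\gamma(t)-p_jt-c_j,\qquad L_j:=\int_{J_j}\frac{dt}t,\qquad L:=\sum_jL_j.$$
It suffices to show that $W\ge L/4$.

Suppose first that $\gamma$ is odd. Then $c_j\ne0$, since otherwise convexity would make $\gamma$ linear on $[0,\sup J_j]$, contrary to $t_0\le\varepsilon$. We have $\ell_j=0$ on $J_j$ and $\ell_j=-2c_j$ on $-J_j$, while $\ell_j'\ne0$ a.e.\ on the rest of $\Omega$. If $\gamma$ is even, then $p_j>0$, since otherwise $\gamma$ would vanish on $[0,\sup J_j]$. In this case $\ell_j'\neq0$ a.e.\ on $\Omega\setminus J_j$.

Let $\beta_j:=L_j/(4L)$ and $\phi_j:=\beta_j^{-1}\1_{[0,\beta_j]}$, a function of mean $1$ on $\T$. For real $n_1,\dots,n_N$ and $\theta\in\T^N$, define
$$G(\theta):=\int_\Omega\prod_{j=1}^N\phi_j\big(\theta_j-n_j\ell_j(t)\big)\,\frac{dt}t.$$
Then
\begin{equation}\label{transfer}
\lambda\,|\{\theta\in\T^N:|G(\theta)|>\lambda\}|\le W\qquad\text{for all }\lambda>0.
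\end{equation}
This follows by transference \cite{Calderon}. Apply the weak $(1,1)$ inequality to the function
$$(x,y)\mapsto\prod_j\phi_j\big(\theta_j+n_j(y-p_jx+c_j)\big),$$
cut off to a disc of radius $\rho$. Except within a bounded distance of the boundary, its transform on the disc equals $G$ at the point $(\theta_j+n_j(y-p_jx))_j$. Integrating in $\theta$, dividing by the area of the disc and letting $\rho\to\infty$ gives (\ref{transfer}).

Now let $n_N\to\infty$, then $n_{N-1}\to\infty$, and so on. In the odd case, use only values with $2n_jc_j\equiv\frac12\pmod1$. On the part of $\Omega$ where $\ell_j'\ne0$, the Lipschitz function $\ell_j$ carries Lebesgue measure to an absolutely continuous measure. So for each $\theta$, the factor $\phi_j(\theta_j-n_j\ell_j(t))$ tends to $1$ in the weak-$*$ topology of $L^\infty$ on that part. The intervals $\pm J_j$ are pairwise disjoint and $\int_\Omega dt/t=0$, so the iterated pointwise limit of $G$ is
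$$G_\infty(\theta)=\sum_jL_j\big(\phi_j(\theta_j)-1\big)-\sigma\sum_jL_j\big(\phi_j(\theta_j+\tfrac12)-1\big),$$
where $\sigma=1$ in the odd case and $\sigma=0$ in the even case. By Fatou's lemma, (\ref{transfer}) survives each limit.

Consider the event that $\theta_j\in[0,\beta_j]$, while $\theta_i\notin[0,\beta_i]\cup[\frac12,\frac12+\beta_i]$ for all $i\ne j$. On this event $G_\infty\ge4L-L>2L$. Since $\sum_i\beta_i=\frac14$, the event has measure at least $\beta_j/2$. These events are disjoint for different $j$, so $W\ge2L\cdot\frac18$.
\end{proof}

\begin{claim}
Theorem \ref{main} implies Theorem \ref{hilbert}.
\end{claim}

\begin{proof}
The upper bound is the total mass of the kernel. For the lower bound, apply Theorem \ref{main} to the single kernel $t^{-1}\1_{\{\varepsilon<|t|<T\}}$, with $E=S\cap(\varepsilon,T)$ and $D(\gamma'(t))=t$ for $t\in E$. This gives $\int_Edt/t\le720\|H_{\varepsilon,T}\|_w$. By Lemma \ref{edges}, the integral of $dt/t$ over the rest of $(\varepsilon,T)$ is at most $4\|H_{\varepsilon,T}\|_w$.
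\end{proof}

To obtain divergence, we use Stein's theorem \cite{Stein} in the following form. Let $\mu_k$ be finite measures on $\T^d$. If, for every $f\in L^1(\T^d)$, the function $\sup_k|\mu_k*f|$ is finite on a set of positive measure, then $f\mapsto\sup_k|\mu_k*f|$ is of weak type $(1,1)$.

\begin{lemma}\label{diverge}
Let $\mu_k$ be probability measures on $\R^d$ whose supports shrink to the origin. If $f\mapsto\sup_k|\mu_k*f|$ is not of weak type $(1,1)$, then some $0\le f\in L^1(\R^d)$ has $\limsup_k\mu_k*f=\infty$ a.e.
\end{lemma}

\begin{proof}
After discarding finitely many $k$, we may assume that all the supports lie in $[-\frac18,\frac18]^d$. A weak $(1,1)$ inequality on $\T^d$ would give one on $\R^d$ for functions supported in a cube of side $\frac14$. It would then hold for all functions: split $f$ along a grid of such cubes, and note that the maximal functions of the pieces have boundedly overlapping supports. So the inequality fails on $\T^d$.

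Stein's theorem now gives $0\le g\in L^1(\T^d)$ with $\sup_k\mu_k*g=\infty$ a.e. Each $\mu_k*g$ is finite a.e., so the limit superior is also infinite a.e. Regard $g$ as a periodic function and take $f(z):=e^{-|z|}g(z)$.
\end{proof}

\begin{claim}
Theorems \ref{max} and \ref{hilbert} imply Corollary \ref{class}.
\end{claim}

\begin{proof}
Suppose that $\rho_1,\dots,\rho_N\in R$, that the intervals $(\rho_j/2,\rho_j)$ are disjoint, and that no edge meets two of them. Then (\ref{N}) gives $\N(R)\ge N/2$. If no edge has $0$ as an endpoint and $\inf R=0$, such scales can be chosen successively, for every $N$. The same is true if no edge is unbounded and $\sup R=\infty$. In both cases $\|M_R\|_w=\infty$. This proves the necessity in (b) and, by Lemma \ref{diverge}, the divergence in (a).

If $\gamma$ is linear on $[0,c]$, then (a) is Lebesgue's theorem on almost every line of a fixed slope. If $\gamma$ is affine on $(0,c)$ and on $(c',\infty)$, with $c<c'$, then $\N((0,\infty))\le2+\log(c'/c)$, which completes (b).

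Finally, if the extended curve is not a line, then $t_0<\infty$, and we may fix $\varepsilon>t_0$ and let $T\to\infty$ in Theorem \ref{hilbert}. If it is a line, then (c) is the classical bound for the truncated Hilbert transform on $\R$.
\end{proof}

The divergence in Corollary \ref{class}(a) extends to hypersurfaces that are merely $C^1$.

\begin{corollary}\label{surface}
Let $\gamma\in C^1(\R^m)$, with $\gamma(0)=0$ and $\nabla\gamma(t)\ne\nabla\gamma(0)$ for a.e.\ $t$ near $0$. Let $B_k$ be any sequence of balls centered at $0$ whose radii tend to $0$. Then some $0\le f\in L^1(\R^{m+1})$ satisfies
$$\limsup_{k\to\infty}\frac1{|B_k|}\int_{B_k}f(x-t,y-\gamma(t))\,dt=\infty\qquad\text{a.e.}$$
\end{corollary}

\begin{proof}
After passing to a subsequence and permuting the coordinates, we may assume that $h(t):=|\partial_1\gamma(t)-\partial_1\gamma(0)|$ is positive on at least a fraction $1/m$ of each $B_k$. Choose $\eta_k>0$ so that $E_k:=\{t\in B_k:h(t)>\eta_k\}$ has measure at least $|B_k|/(2m)$. Since $h$ is continuous and $h(0)=0$, we may thin the sequence further so that $h\le\eta_{k-1}$ on $B_k$, where $\eta_0:=\infty$. In particular $\eta_k<\eta_{k-1}$.

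Put $D(b):=|B_k|$ when $\eta_k<|b-\partial_1\gamma(0)|\le\eta_{k-1}$, and $D:=1$ elsewhere. Theorem \ref{main}, with $E=E_1\cup\dots\cup E_N$, shows that the maximum of the first $N$ averages has weak $(1,1)$ norm at least $N/(1440m)$. Now apply Lemma \ref{diverge}.
\end{proof}

\section{Prescribing the Heights of the Projections}

If $P$ is a probability density, then $\tau|\{P_b>\tau\}|\le1$ for every slope $b$ and every height $\tau$. We show that one density can come within a constant of this bound, on average over $b$, at heights that are prescribed up to a common factor.

\begin{proposition}\label{key}
Let $\nu$ be a finite Borel measure on $\R$, and let $D:\R\to(0,\infty)$ be a Borel function. Then there exist $\lambda>0$ and a continuous, compactly supported probability density $P$ on $\R^2$ such that
$$\int_\R\lambda D(b)\,\big|\{s:P_b(s)>\lambda D(b)\}\big|\,d\nu(b)\ge\frac{\nu(\R)}{720}.$$
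\end{proposition}

\begin{claim}
Proposition \ref{key} implies Theorem \ref{main}.
\end{claim}

\begin{proof}
Let $\nu$ be the image under $\partial_1\gamma$ of the measure $\1_E(t)\,dt/D(\partial_1\gamma(t))$. It is finite by (\ref{hyp}). Take $P$ and $\lambda$ from the proposition.

Write $x=(x_1,x')\in\R\times\R^{m-1}$, and fix a continuous, compactly supported probability density $\chi$ on $\R^{m-1}$. (When $m=1$, omit $\chi$ and the primed variables.) For $\delta>0$, define
$$f_\delta(x,y):=\delta^{-2m}\,P\Big(\frac{x_1}\delta,\frac y\delta\Big)\,\chi\Big(\frac{x'}{\delta^2}\Big),$$
so that $\|f_\delta\|_1=1$. The substitution $t=x-(\delta u,\delta^2u')$ gives
$$\delta\,U_jf_\delta\big(x,\gamma(x)+\delta s\big)=\iint P\Big(u,\,s+\frac{\gamma(x)-\gamma(t)}\delta\Big)\chi(u')\,k_j(t)\,du\,du'.$$
Suppose that $\gamma$ is differentiable at $x$ and that every $k_j$ is continuous at $x$. Put $b(x):=\partial_1\gamma(x)$. As $\delta\to0$, the difference quotient tends to $b(x)u$. By dominated convergence, the right side tends to $k_j(x)P_{b(x)}(s)$ for every $s$.

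The map $(x,s)\mapsto(x,\gamma(x)+\delta s)$ multiplies Lebesgue measure by $\delta$. Testing $U$ on $f_\delta$ at height $\lambda/\delta$ therefore gives
$$\|U\|_w\ge\lambda\,\big|\{(x,s):\delta\,Uf_\delta(x,\gamma(x)+\delta s)>\lambda\}\big|.$$
Let $\delta\to0$. By Fatou's lemma and (\ref{hyp}),
$$\|U\|_w\ge\lambda\int_E\big|\{s:P_{b(x)}(s)>\lambda D(b(x))\}\big|\,dx=\int_\R\lambda D(b)\,\big|\{P_b>\lambda D(b)\}\big|\,d\nu(b)\ge\frac{\nu(\R)}{720}.\qedhere$$
\end{proof}

It remains to prove Proposition \ref{key}, and we may assume that $\nu\ne0$.

\section{Defining the Densities $P^a$}

By Lusin's theorem there is a compact set $Z$, with $\nu(Z)\ge\frac12\nu(\R)$, on which $D$ is continuous. We will use only slopes $b\in Z$. By Tietze's theorem, we may therefore change $D$ outside $Z$ so that it is continuous on $\R$ and
$$0<d_0\le D\le d_1<\infty.$$
Fix $B\ge1$ with $Z\subset[-B+1,B-1]$, and then fix $0<\eta<\frac14$ such that
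\begin{equation}\label{slow}
\tfrac12D(b)\le D(b')\le2D(b)\qquad\text{whenever }b\in Z\text{ and }|b'-b|\le2\eta.
\end{equation}
The last parameter is $\Lambda\ge1$, which will be taken large in terms of $d_0,d_1,B$ and $\eta$.

\begin{definition}
Let
$$b_1:=-B,\qquad b_{i+1}:=b_i+\frac1{\Lambda D(b_i)},$$
and let $n$ be the largest index with $b_n\le B$. For $\epsilon\in\{0,1\}^n$, put
$$x_\epsilon:=\sum_{i=1}^n\epsilon_i2^{-i},\qquad y_\epsilon:=\sum_{i=1}^nb_i\epsilon_i2^{-i}.$$
With $\psi(x,y):=4^n(1-2^n|x|)_+(1-2^n|y|)_+$, define for $|a|\le\eta$
$$P^a(x,y):=2^{-n}\sum_\epsilon\psi(x-x_\epsilon,\ y-y_\epsilon-ax_\epsilon).$$
\end{definition}

Each $P^a$ is a continuous, compactly supported probability density. From the bounds on $D$,
\begin{equation}\label{steps}
0<b_{i+1}-b_i\le\frac1{\Lambda d_0},\qquad n\le1+2B\Lambda d_1.
\end{equation}
The projections of $P^a$ are
\begin{equation}\label{proj}
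P^a_b(s)=2^{-n}\sum_\epsilon\psi_b(s-z_\epsilon),\qquad z_\epsilon:=y_\epsilon-(b-a)x_\epsilon=\sum_{i=1}^n(b_i-b+a)\,\epsilon_i2^{-i}.
\end{equation}
For $b\in Z$, the probability density $\psi_b$ is bounded by $2^n$ and vanishes outside $[-B2^{-n},B2^{-n}]$.

\section{Two Estimates for the Projections}

The first estimate confines each projection to a small set.

\begin{lemma}\label{support}
If $\Lambda$ is large enough, then for all $b\in Z$ and $|a|\le\eta$,
$$\big|\{s:P^a_b(s)>0\}\big|\le\frac5{\Lambda D(b)}.$$
\end{lemma}

\begin{proof}
Let $b':=b-a$, let $i$ be the largest index with $b_i\le b'$, and let $q:=\lfloor\eta\Lambda d_0\rfloor$. We may assume $q\ge1$. By (\ref{steps}), the slopes $b_i,\dots,b_{i+q}$ lie within $\eta$ of $b'$, and hence within $2\eta$ of $b$. In particular $i+q\le n$. By (\ref{slow}) and (\ref{steps}),
$$0<b_{i+l}-b'\le\frac{2l}{\Lambda D(b)}\quad(1\le l\le q),\qquad 0<b_{i+l}-b'\le\frac l{\Lambda d_0}\quad(l>q).$$
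Fix $\epsilon_1,\dots,\epsilon_i$ and let the other digits vary. Since $\sum_{l\ge1}l2^{-l}=2$ and $\sum_{l>q}l2^{-l}=(q+2)2^{-q}$, the point $z_\epsilon$ in (\ref{proj}) stays in an interval of length
$$2^{-i}\Big(\frac4{\Lambda D(b)}+\frac{(q+2)2^{-q}}{\Lambda d_0}\Big).$$
Enlarge this interval by $B2^{-n}$ at each end, and sum over the $2^i$ choices of $\epsilon_1,\dots,\epsilon_i$. This gives
$$\big|\{P^a_b>0\}\big|\le\frac4{\Lambda D(b)}+\frac{(q+2)2^{-q}}{\Lambda d_0}+2B2^{-q}.$$
The last two terms decay exponentially in $\Lambda$, so their sum is eventually at most $1/(\Lambda d_1)$.
\end{proof}

The second estimate prevents further concentration. We write $\E$ for the average over $a\in[-\eta,\eta]$.

\begin{lemma}\label{energy}
If $\Lambda$ is large enough, then for all $b\in Z$,
$$\E\int_\R P^a_b(s)^2\,ds\le9\Lambda D(b).$$
\end{lemma}

\begin{proof}
Let $g(z):=\int\psi_b(s)\psi_b(s+z)\,ds$. This is a probability density, bounded by $2^n$, which vanishes for $|z|>2B2^{-n}$. For an ordered pair $(\epsilon,\epsilon')$, write $\Delta x:=x_\epsilon-x_{\epsilon'}$ and $\Delta y:=y_\epsilon-y_{\epsilon'}$. By (\ref{proj}),
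\begin{equation}\label{pairs}
\E\int P^a_b(s)^2\,ds=4^{-n}\sum_{\epsilon,\epsilon'}\E\,g\big(\Delta y-(b-a)\Delta x\big).
\end{equation}
The pairs with $\epsilon=\epsilon'$ contribute at most $1$. For every other pair $\Delta x\ne0$, and
\begin{equation}\label{one}
\E\,g\big(\Delta y-(b-a)\Delta x\big)\le\frac1{2\eta|\Delta x|}.
\end{equation}

Say that a pair has \emph{level} $i$ if $\epsilon$ and $\epsilon'$ first differ in the $i$th digit. Then $|\Delta x|<2^{1-i}$. Moreover, for one of the $2^{i-1}$ odd multiples $v$ of $2^{-i}$ in $(0,1)$, the smaller of $x_\epsilon,x_{\epsilon'}$ is less than $v$ and the larger is at least $v$. So at most $2^ik$ ordered pairs of level $i$ have $|\Delta x|=k2^{-n}$. Summing over $1\le k\le2^n\rho$, we obtain for every $\rho>0$
\begin{equation}\label{count}
4^{-n}\sum_{\substack{\text{level }i\\|\Delta x|\le\rho}}\frac1{|\Delta x|}\le2^i\rho.
\end{equation}

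First consider the levels with $|b_i-b|\le2\eta$. By (\ref{one}) and (\ref{count}) with $\rho=2^{1-i}$, each contributes at most $1/\eta$ to (\ref{pairs}). By (\ref{slow}), these slopes are at least $1/(2\Lambda D(b))$ apart, so there are at most $1+8\eta\Lambda D(b)$ of them. Their total contribution is at most $8\Lambda D(b)+1/\eta$.

Now suppose that $|b_i-b|>2\eta$, so that $|b_i-b+a|\ge\eta$ for all $|a|\le\eta$. By (\ref{steps}), a pair of level $i$ satisfies
$$|\Delta y-b_i\Delta x|\le\sum_{l\ge1}\frac l{\Lambda d_0}\,2^{-i-l}=\frac{2^{1-i}}{\Lambda d_0}.$$
Its term in (\ref{pairs}) therefore vanishes unless
$$|\Delta x|\le\frac1\eta\Big(\frac{2^{1-i}}{\Lambda d_0}+2B2^{-n}\Big).$$
By (\ref{one}), (\ref{count}) and (\ref{steps}), all these levels together contribute at most
$$\frac1{\eta^2}\sum_{i=1}^n\Big(\frac1{\Lambda d_0}+B2^{i-n}\Big)\le\frac1{\eta^2}\Big(\frac{1+2Bd_1}{d_0}+2B\Big).$$
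Thus (\ref{pairs}) is at most $8\Lambda D(b)+C$, where $C$ depends on neither $\Lambda$ nor $b$. It suffices to take $\Lambda\ge C/d_0$.
\end{proof}

\section{Completion of the Proof}

Fix $\Lambda$ large enough for both lemmas, and put
$$\lambda:=\frac\Lambda{10},\qquad F^a_b:=\{s:P^a_b(s)>\lambda D(b)\}.$$
Let $b\in Z$. By Lemma \ref{support}, the integral of $P^a_b$ over the complement of $F^a_b$ is at most
$$\lambda D(b)\cdot\frac5{\Lambda D(b)}=\frac12.$$
Since $P^a_b$ has integral $1$, the Cauchy--Schwarz inequality in $(a,s)$ and Lemma \ref{energy} give
$$\frac14\le\Big(\E\int_{F^a_b}P^a_b(s)\,ds\Big)^2\le9\Lambda D(b)\,\E|F^a_b|=90\,\lambda D(b)\,\E|F^a_b|.$$
Integrating over $Z$, we find
$$\E\int_Z\lambda D(b)\,|F^a_b|\,d\nu(b)\ge\frac{\nu(Z)}{360}\ge\frac{\nu(\R)}{720}.$$
For some $a$, the inner integral is at least its average, and we take $P:=P^a$. Since $D$ was not altered on $Z$, this proves Proposition \ref{key}. Theorem \ref{main} and all the results of Sections 1 and 3 follow. \qed

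\section{Notes on the Proof}

We close with the roles of the parameters and the scope of the results.

\begin{itemize}
\item The quantity $\N(R)$ has a geometric meaning. Let $\nu_r$ be the distribution of the slope $\gamma'(t)$ when $t$ is uniform in $(0,r)$. Then $\N(R)$ is the total mass of the least measure that dominates every $\nu_r$, $r\in R$. It does not depend on how far apart the slopes are, which explains why flatness makes no difference.

\item The shear parameter $a$ is needed because $\nu$ may be singular, as it is when $\gamma$ has edges. Lemma \ref{support} holds for each slope, but Lemma \ref{energy} needs an average, and the shear supplies one.

\item The order of the choices matters. The parameter $\eta$ depends on $D$, the parameter $\Lambda$ depends on $\eta$, and $\delta$ tends to zero only after $P$ is fixed. This is why the constants are absolute and why differentiability a.e.\ is enough. It also means that the proof gives no bound on the height of the test functions that is uniform over all curves.

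\item The assumption $\varepsilon\ge t_0$ in Theorem \ref{hilbert} ensures that no line contains both a positive and a negative edge of the truncated curve. Such a pair would cancel, as it does in the ordinary Hilbert transform.

\item The upper bound in Theorem \ref{max} uses that each slope occurs on a single interval. Theorem \ref{main} applies without convexity, but we claim no matching upper bound for curves that return to the same slopes at many scales. We have not tried to optimize the numerical constants.
\end{itemize}

\end{document}
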